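\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\sh}{sh}
\newcommand{\bH}{\mathbf H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Exact degree conditions for rainbow Hamilton cycles in hypergraph systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bH=\{H_i\}_{i\in[n]}$ be a system of $k$-graphs on a common set of $n$ vertices, where $k\ge3$ and $n$ is large. Tang, Wang, Wang and Yan proved that $\bH$ has a rainbow tight Hamilton cycle if $\delta_{k-2}(H_i)\ge(5/9+o(1))\binom n2$ for all $i$. In this paper we determine the exact threshold: with $N=n-k+2$, the condition $\delta_{k-2}(H_i)>\binom N2-\lceil N/3\rceil(\lfloor 2N/3\rfloor-1)$ suffices and is best possible. For every $1\le d\le k-2$ we also give an explicit minimum $d$-degree condition. It is best possible for all large $n$ in an arithmetic progression, and best possible up to $O(n^{k-d-1})$ for the other $n$.
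\end{abstract}
\maketitle

\section{Introduction}
By Dirac's theorem \cite{Dirac}, minimum degree $n/2$ forces a Hamilton cycle in a graph on $n\ge3$ vertices, and no smaller bound does. Most extensions of this theorem to hypergraphs are known only up to an error term. We are interested in exact ones.

\subsection{Hamilton cycles in hypergraphs}
The minimum $d$-degree $\delta_d(H)$ of a $k$-graph $H$ is the least number of edges containing a $d$-set of vertices. All our paths and cycles are \emph{tight}: their edges are the sets of $k$ consecutive vertices. Throughout the paper,
\[
r=k-d,\qquad h=r+1,\qquad N=n-d,\qquad \cJ=\{\lfloor h/2\rfloor,\lceil h/2\rceil\}.
\]
For $j\in\cJ$ we write $\ell=h-j$, $p=j/h$ and $q=1-p$, and we put
\[
\beta=\binom hjp^jq^\ell,\qquad M(N)=\frac hN\binom{pN}{j}\binom{qN}{\ell}.
\]
Binomial coefficients are read as polynomials in the upper entry. Neither $\beta$ nor $M(N)$ depends on the choice of $j$, and $M(N)=(\beta+O(1/n))\binom nr$.

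The study of Hamilton cycles in $k$-graphs goes back to Katona and Kierstead \cite{KK}. For $r=1$, R\"odl, Ruci\'nski and Szemer\'edi found the asymptotic threshold \cite{RRS08}, and the exact one when $k=3$ \cite{RRS11}. Han and Zhao \cite{HZ} showed that the threshold is at least $(1-\beta-o(1))\binom nr$, and Lang and Sanhueza-Matamala \cite{LS22} conjectured that this is the truth. For $r=2$, where $1-\beta=5/9$, this was proved in \cite{RRRSS} for $k=3$ and in \cite{LS22,PRRS} for all $k$. Lang, Schacht and Volec \cite{LSV} settled the case $r=3$, where $1-\beta=5/8$. Recently Lin, Wang, Zhang and Zhou \cite{LWZZ} proved the conjecture for odd $r$ and $k\ge(1+2\beta)r$.

\subsection{Rainbow settings in hypergraph systems}
A \emph{$k$-graph system} is a family $\bH=\{H_i\}_{i\in[n]}$ of $k$-graphs on one $n$-set $V$, and its indices are called \emph{colors}. A path or cycle is \emph{rainbow} if its edges are assigned distinct colors so that an edge of color $i$ belongs to $H_i$. Joos and Kim \cite{JK} proved the exact rainbow version of Dirac's theorem, and Cheng, Han, Wang, Wang and Yang \cite{CHWWY} obtained the asymptotic threshold for $r=1$. The next result answered a question of Gupta, Hamann, M\"uyesser, Parczyk and Sgueglia \cite{GHMPS}, who also raised the problem of exact thresholds.

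\begin{theorem}[Tang, Wang, Wang and Yan \cite{TWWY}]\label{old}
Let $k\ge3$, $\gamma>0$ and let $n$ be large. Every $k$-graph system with $\delta_{k-2}(H_i)\ge(5/9+\gamma)\binom n2$ for $i\in[n]$ has a rainbow Hamilton cycle.
\end{theorem}

We replace this bound by the exact one.

\begin{theorem}\label{main}
For every $k\ge3$ there is $n_0$ such that the following holds for $n\ge n_0$ and $N=n-k+2$. If a $k$-graph system satisfies
\[
\delta_{k-2}(H_i)>\binom N2-\Big\lceil\frac N3\Big\rceil\Big(\Big\lfloor\frac{2N}3\Big\rfloor-1\Big)\qquad\text{for all }i\in[n],
\]
then it has a rainbow Hamilton cycle. The bound is best possible for every $n\ge n_0$.
\end{theorem}

The method also applies to all smaller $d$.

\begin{theorem}\label{general}
For all $1\le d\le k-2$ there is $n_0$ such that the following holds for $n\ge n_0$. If a $k$-graph system satisfies
\[
\delta_d(H_i)>\binom Nr-M(N)\qquad\text{for all }i\in[n],
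\]
then it has a rainbow Hamilton cycle. The bound is best possible if $r$ is odd and $N$ is even, and if $r$ is even and $r+1$ divides $N$. For the other $n$ it is best possible up to $O(n^{r-1})$.
\end{theorem}

It was conjectured in \cite{TWWY} that the rainbow threshold for $d=k-3$ is $5/8$, and more generally that rainbow and uncolored thresholds agree asymptotically. Theorem \ref{general} implies this for all $d\le k-2$, as well as the conjecture of \cite{LS22}. For $r\ge3$ we do not determine the exact threshold in the remaining residue classes of $n$.

\subsection{Notation and preliminary}
We write $A+v$ and $A-v$ for adding and deleting an element. The \emph{faces} of a $k$-set are its $(k-1)$-subsets. The \emph{weight} $\omega(e)$ of a $k$-set is the proportion of colors $c$ with $e\in H_c$, and the \emph{missing weight} of a set $S$ is $\sum_{e\supseteq S}(1-\omega(e))$. Given a partition $V=X\cup Y$, the \emph{type} of a set $A$ is $|A\cap X|$, and \emph{layer} $J$ is the family of $k$-sets of type $J$. Note that $\Bin(r,p)$ has exactly two modes, $j-1$ and $j$, each of probability $\beta$.

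We argue with sequences of hypergraphs and pass to subsequences freely. The expressions $o(1)$, ``almost all'' and ``positive density'' refer to the sequence, and $A\approx B$ means that $A\triangle B$ has density $o(1)$. The letters $\kappa$ and $C$ denote a small and a large positive constant that depend only on $k$ and may change from line to line. We use McDiarmid's inequality, the weak regularity lemma, and Erd\H os's theorem \cite{Erdos} with supersaturation: a $t$-partite $t$-graph of positive density with large parts contains a positive proportion of the possible complete $t$-partite subgraphs of any fixed size.

The lower bounds come from the construction of \cite{HZ} with one vertex of full degree added, as in \cite{KK}.

\begin{proposition}\label{lower}
Let $a+b=N$ with $a=pN+O(1)$, and let $n$ be large. There is an $n$-vertex $k$-graph $H$ without a Hamilton cycle such that
\[
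\delta_d(H)=\binom Nr-\max\Big\{\binom{a-1}{j-1}\binom b\ell,\ \binom aj\binom{b-1}{\ell-1}\Big\}.
\]
\end{proposition}
\begin{proof}
Let $i=\lfloor(d-1)p\rfloor$ and $J=i+j$, so that $|J-kp|<1$. Take a partition $V=X\cup Y\cup\{z\}$ with $|X|=a+i$, and let the non-edges be the $k$-sets of type $J$ avoiding $z$. A Hamilton cycle would give a Hamilton path in $H-z$ whose edges all have type greater than $J$, or all have type less than $J$. Then $|kp-J|\ge1-o(1)$, a contradiction. The two terms in the maximum count the non-edges containing a $d$-subset of $V-z$ of type $i+1$ and $i$, respectively. Every other $d$-set lies in at most $(\beta-\kappa)\binom nr$ non-edges.
\end{proof}

Taking $a=\lceil pN\rceil$ with $p\le1/2$, and all $H_i$ equal to $H$, proves the optimality claims in Theorems \ref{main} and \ref{general}. For the upper bounds we first describe the nearly extremal systems.

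\begin{definition}
Consider a sequence of systems. Suppose that $|X|=(p+o(1))n$ for some $j\in\cJ$, and that layer $J$ has mean weight $o(1)$. We call $(X,J)$ a \emph{bottleneck} if $j\le J\le j+d-1$, and a \emph{central} bottleneck if moreover $|J-kp|\le1$. We call $(X,J)$ a \emph{space barrier} if $d=1$ and $J=j-1$.
\end{definition}

\begin{theorem}[Stability Theorem]\label{stability}
Let $1\le d\le k-2$. Every sequence of systems with $n\to\infty$, with $\delta_d(H_i)\ge(1-\beta-o(1))\binom nr$ for all $i$, and without rainbow Hamilton cycles has a subsequence with a central bottleneck or a space barrier.
\end{theorem}

For a bottleneck we may assume $p\le1/2$, by exchanging $X$ and $Y$. A $d$-set is \emph{critical} if it has type $J-j$ or $J-j+1$; for a space barrier these are the vertices of $Y$. Layer $J$ takes up a $(\beta+o(1))$-proportion of the $k$-sets containing a critical set. Under the degree condition of Theorem \ref{stability} it follows that
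\begin{equation}\label{layers}
\text{every other layer whose members contain critical sets has mean weight }1-o(1).
\end{equation}
This applies in particular to the layers $J\pm1$.

\subsection{Organisation of the paper}
In Section 2 we study single links by means of vertex isoperimetry in Hamming graphs. The basic inequality is due to Harper \cite{Harper}, and it was applied to tight components in \cite{LWZZ}. We need to locate its extremal cases, so we give a proof. In Section 3 we find a rainbow Hamilton framework in almost every small subsystem. In Section 4 we deduce Theorem \ref{stability} by a colored form of the blow-up covers of Lang and Sanhueza-Matamala \cite{LS24}. Section 5 prepares the extremal cases, which are settled in Sections 6 and 7. Section 8 contains a concluding conjecture.

\section{Tools}
\subsection{Sums of Bernoulli variables}
\begin{lemma}\label{bernoulli}
Let $S$ be a sum of $r$ independent Bernoulli variables with means $p_1,\dots,p_r$.
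\begin{itemize}
\item[(a)] $\max_m\Pr(S=m)\ge\beta$, with equality only if $p_1=\dots=p_r=j/h$ for some $j\in\cJ$.
\item[(b)] There is a small $\eta=\eta(r)>0$ such that $\Pr(S=m)\ge\beta+4\eta$ for every integer $m$ with $\Pr(S<m)=\Pr(S>m)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Add one more Bernoulli variable so that the mean becomes an integer $m$. By Hoeffding \cite[Theorem 5]{Hoeffding}, a sum of $h$ independent Bernoulli variables with mean $m$ equals $m$ with probability at least $c_m=\binom hm m^m(h-m)^{h-m}h^{-h}$, and equality requires equal means. As $c_{m+1}/c_m=(1+\frac1m)^m/(1+\frac1{h-m-1})^{h-m-1}$, we have $c_m\ge\beta$, with equality only for $m\in\cJ$. Adding a variable does not increase the largest atom, so (a) follows.

(b) By compactness it suffices to prove $\Pr(S=m)>\beta$. Fix $m$, minimize $\Pr(S=m)$ subject to the hypothesis, and among the minimizers maximize $\sum_i\Pr(S=i)^2$. The law of $S$ is an injective affine function of $(p_1+p_2,p_1p_2)$. If $0<p_1<p_2<1$, this pair can move in both directions along a line that preserves the hypothesis, contrary to our choice. After a shift we may thus assume $S\sim\Bin(s,\theta)$ with $s\le r$. Unless $S$ is constant, $0<m<s$.

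Let $u=s+1-m$, and let $P_i$ be the point probabilities of $\Bin(s,m/(s+1))$. For $1\le i\le\min\{m,u-1\}$, the ratio $P_{m+i}/P_{m-i}$ is the preceding ratio multiplied by
\[
\frac{m^2(u-i)(u+i-1)}{u^2(m+i)(m-i+1)},
\]
and this factor is at least $1$ exactly when $i(i-1)(u-m)\ge mu$. So $D_i=P_{m+i}-P_{m-i}$ is nonpositive up to some index $i_0\ge1$ and nonnegative afterwards. Hence $i_0\sum_{i\ge1}D_i\le\sum_{i\ge1}iD_i=sm/(s+1)-m<0$. This gives $\theta>m/(s+1)$, and by symmetry $\theta<(m+1)/(s+1)$. Thus $m$ is the unique mode of $S$, and (a) holds with strict inequality.
\end{proof}

\subsection{Isoperimetry}
Let $\Omega=\Omega_1\times\dots\times\Omega_r$ be a finite set with a product probability measure $\mu$. Two points are \emph{adjacent} if they differ in one coordinate, and components refer to this adjacency. Let $A^+$ consist of $A$ and its neighbors, and let $\partial A=A^+\setminus A$. Put $\rho=(1-\beta)/2$, and call $A$ \emph{large} if $\mu(A)>\rho$. We identify an $r$-graph on $V$ with the symmetric set of its ordered edges in $V^r$, under the uniform measure.

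Suppose first that $\Omega_i=\{0,1\}$ and $p_i=\Pr(x_i=1)$ for $i\ge2$. Let
\[
F(t)=\Pr(x_2+\dots+x_r+\Theta\ge t),
\]
where $\Theta$ is independent and uniform on $[0,1]$. For $m\in\mathbb Z$ and $\theta\in[0,1]$ we have $F(m-\theta)=\Pr(S_\theta\ge m)$, where $S_\theta$ is $x_2+\dots+x_r$ plus a Bernoulli variable of mean $\theta$. Define $\psi(F(t))=F(t-1)$ when $F(t)>0$, and extend $\psi$ continuously to $0$. Sums of Bernoulli variables are log-concave, so $\psi$ is concave. Also $\psi(F(t))\ge F(t-1)$ for all $t$. The next lemma is a variant of an inequality of Bollob\'as and Leader \cite{BL}.

\begin{lemma}\label{cube}
If $A$ is increasing in $x_2,\dots,x_r$ and $\mu(A)=F(t)>0$, then $\mu(A^+)\ge F(t-1)$. If equality holds, all $p_i$ lie in $(0,1)$ and $t\in(1,r)\setminus\mathbb Z$, then $\mu(A\mid x_r=1)=F_0(t-1)$, where $F_0$ is defined like $F$ without $x_r$.
\end{lemma}
\begin{proof}
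We use induction on $r$; for $r=1$ we have $A^+=\Omega$. We may assume $0<p_r<1$. Let $a_0\le a_1$ be the measures of the two sections of $A$, and let $\psi_0$ correspond to $F_0$. Then
\begin{gather*}
p_ra_1+(1-p_r)a_0=F(t)=p_rF_0(t-1)+(1-p_r)F_0(t),\\
\mu(A^+)\ge p_r\psi_0(a_1)+(1-p_r)a_1 .
\end{gather*}
This gives the claim if $a_1\ge F_0(t-1)$, strictly if $a_1>F_0(t-1)$. Otherwise $F_0(t)<a_0\le a_1<F_0(t-1)$, and concavity yields
\[
\mu(A^+)\ge p_r\psi_0(a_1)+(1-p_r)\psi_0(a_0)\ge p_r\psi_0(F_0(t-1))+(1-p_r)\psi_0(F_0(t))\ge F(t-1).
\]
Under the additional assumptions this is strict. Indeed, if $t<r-1$, then $\psi_0$ has a corner at $F_0(\lfloor t\rfloor)$ by strict log-concavity. If $t>r-1$, then $\psi_0(F_0(t))=\psi_0(0)>F_0(t-1)$.
\end{proof}

Two operations reduce a general $\Omega$ to this case. To \emph{compress} $A$ in direction $i$, represent $\Omega_i$ by subintervals of $[0,1]$, and replace the section of $A$ on each line in direction $i$ by the terminal interval of the same measure. After subdivision the space is again finite. The section of $A^+$ on such a line is the whole line if $A$ meets it, and otherwise it is the union of the sections of $A$ on the neighboring lines. So compression does not increase $\mu(A^+)$, and compressing in all directions makes $A$ increasing. Secondly, the probability measures on $\Omega_i$ satisfying one linear equation form a polytope whose vertices are supported on at most two points.

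\begin{lemma}\label{giant}
\begin{itemize}
\item[(a)] If $\mu(A)\ge\rho-2\eta$, then $\mu(A^+)\ge1-\rho+2\eta$. In particular, if $\mu(\partial A)\le\beta+\eta$, then $|\mu(A)-\rho|\ge\eta$.
\item[(b)] Every $G\subseteq\Omega$ with $\mu(G)\ge1-\beta-\eta$ has exactly one large component, called its \emph{giant}.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Compress $A$. Then replace the factors of $\mu$ one at a time by two-point measures, keeping $\mu(A)$ fixed and not increasing $\mu(A^+)$. Choose $t$ with $F(t)+F(t-1)=1$. Lemma \ref{bernoulli}(b) gives $F(t-1)-F(t)\ge\beta+4\eta$. Hence $\psi(\rho-2\eta)\ge1-\rho+2\eta$, and Lemma \ref{cube} applies.

(b) Move the factors of $\mu$ one at a time along segments to point masses, never decreasing $\mu(G)$. The boundary of a component misses $G$, so by (a) no component becomes large or ceases to be large on the way. At the end exactly one component is large.
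\end{proof}

\subsection{Extremal links}
For $X\subseteq V$, the \emph{ball} $B_j(X)\subseteq V^r$ consists of the tuples with at least $j$ entries in $X$. Put $v_j=\Pr(\Bin(r,p)\ge j)$.

\begin{lemma}\label{extremal}
Let $A\subseteq V^r$ be symmetric and large, with $\mu(\partial A)\le\beta+o(1)$. Suppose that
\begin{itemize}
\item[(a)] another such set $A'$ is disjoint from $A$, or
\item[(b)] some $w\colon V\to[0,\infty)$ with $\EE w\le1$ satisfies $\sum_iw(x_i)\ge h-o(1)$ for all $x\in A$.
\end{itemize}
Then $A\approx B_j(X)$ for some $j\in\cJ$ and some $X$ of density $p+o(1)$, and so $\partial A\approx B_{j-1}(X)\setminus B_j(X)$. Moreover $A'\approx V^r\setminus A$ in case (a), and $\EE|w-\one_X/p|=o(1)$ in case (b).
\end{lemma}
\begin{proof}
\textbf{Step 1: the exact problem in $\{0,1\}^r$.} Here the biases $p_i$ are arbitrary, $A$ is increasing, $A'$ is decreasing, and there are no error terms or symmetry. In (b), each coordinate has its own increasing function $w_i\ge0$ of mean at most $1$. We show that, for some $j\in\cJ$, all $p_i$ equal $p$ and $A=\{x:|x|\ge j\}$. We also show that $A'$ is the complement of $A$ in (a), and that $w_i(x_i)=x_i/p$ in (b).

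Choose $\theta$ such that $S=S_\theta$ has two modes $m-1$ and $m$, of probability $\tau\ge\beta$. The concave function $\psi(v)-v$ exceeds $\beta$ at $\rho$, and it is at least $\tau$ at $\Pr(S>m)$ and at $\Pr(S\ge m)$. So Lemma \ref{cube} shows that every increasing $B$ with $\mu(\partial B)\le\beta$ satisfies
\begin{equation}\label{window}
\mu(B)\ge\Pr(S\ge m)\ \text{ if $B$ is large},\qquad \mu(B)\le\Pr(S>m)\ \text{ otherwise}.
\end{equation}
Suppose that equality holds for a large $B$. Then $\tau=\beta$, so $p_2=\dots=p_r=\theta=p$ and $\mu(B)=v_j$ for some $j\in\cJ$. If $|\cJ|=2$, the two numbers $v_j$ have odd denominators and sum to $1$, so they differ. In both cases below we obtain equality for a set $B$ that does not depend on the order of the coordinates. Hence $p_1=p$ as well.

In (a), the reflected form of \eqref{window} gives $\mu(A')\ge\Pr(S<m)$. So equality holds for $A$, and $A'$ is its complement. Exchanging $A$ and $A'$, we may assume $j\ge2$. By Lemma \ref{cube} with $t=j-p$, applied to each coordinate, $\EE(|x|\one_A)$ is the same as for $\{|x|\ge j\}$. The latter set is the unique maximizer of this quantity among sets of measure $v_j$, so it equals $A$.

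In (b) we prove a weighted relative of the shadow inequalities of Katona \cite{Katona} and Frankl \cite{Frankl}. Regard points as subsets of $[r]$ and put $a_i=1-w_i(0)\in[0,1]$. Then $p_i(w_i(1)-1)\le(1-p_i)a_i$, and every $x\in A$ satisfies $\sum_{i\in x}(w_i(1)-1)\ge1+\sum_{i\notin x}a_i$. Let each point $y$ distribute its mass among the points $y+i$, $i\notin y$, in proportion to $a_i$. A point $x\in A$ receives at least
\[
\frac{\sum_{i\in x}a_i\,\mu(x-i)}{1+\sum_{i\notin x}a_i}\ge\mu(x)\,\frac{\sum_{i\in x}(w_i(1)-1)}{1+\sum_{i\notin x}a_i}\ge\mu(x).
\]
Thus $\mu(\sh A_t)\ge\mu(A_t)$, where $A_t$ is the family of $t$-sets in $A$ and $\sh$ is the lower shadow. For $A^t=\bigcup_{i\ge t}A_i$ it follows that $\mu(\partial A^t)-\mu(\partial A^{t+1})\ge\mu(\sh A_t)-\mu(A_t)\ge0$. Take the greatest $t$ for which $A^t$ is large. By \eqref{window},
\[
\tau\le\mu(A_t)\le\mu(\sh A_t)\le\mu(\partial A^t)\le\mu(\partial A)\le\beta .
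\]
So equality holds in \eqref{window} for $A^t$, and $\partial A^t=\sh A_t$. This forces $A^t=\{|x|\ge t\}$ and $t=j$. The average of $\sum_iw_i$ over the $j$-sets is at most $h-\frac1r\sum_iw_i(0)$, with equality only if all $w_i$ have mean $1$. Hence $w_i(x_i)=x_i/p$, and $A=A^j$.

\textbf{Step 2: random boxes.} Return to $V^r$. In (a), compress $A$ upwards and $A'$ downwards; they remain disjoint. In (b), truncate $w$ at $h$, order $V$ by $w$ and compress $A$ upwards; the hypothesis is preserved. Let $\Phi$ be $\max\{\mu(\partial A),\mu(\partial A')\}$ in (a) and $\mu(\partial A)$ in (b). For $i=1,\dots,r$ in turn, write the $i$th factor as a mixture of two-point measures $\nu_i$ that preserve $\mu(\partial A)-\mu(\partial A')$ in (a) and the mean of $w$ in (b), and pick $\nu_i$ at random from the mixture. Then $\Phi$ is a martingale.

By Lemma \ref{giant}(a) and linear interpolation, the sets stay large as long as $\Phi\le\beta+\eta$. From any such stage we could continue without increasing $\Phi$ and reach a cube, where $\Phi\ge\beta-o(1)$ by Step 1 and compactness. So at each step every $\nu_i$ gives $\Phi\ge\beta-o(1)$. By Markov's inequality, with probability $1-o(1)$ we have $\Phi=\beta+o(1)$ throughout. The final box is then as in Step 1 for some $j$, up to errors $o(1)$ in the $p_i$ and $w_i$.

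In (b), each of the independent measures $\nu_1$ and $\nu_2$ determines $j$, so $j$ is almost always the same. Hence $\EE|w-\one_X/p|=o(1)$ for $X=\{w\ge1\}$, the set $X$ has density $p+o(1)$, and $\mu(A)=v_j+o(1)$. As $\EE w\le1$, this also holds for the untruncated $w$. The original $A$ is therefore almost contained in $B_j(X)$ and has almost the same measure, which proves (b).

In (a), condition on a typical $\nu_1$, with points $z^-<z^+$; it determines $j$. The set $A^+$ meets a typical box in $\{|x|\ge j-1\}$, because $\Phi=\beta+o(1)$. So the section of $A$ at $z^+$ and the section of $A^+$ at $z^-$ both have measure $u_j+o(1)$, where $u_j=\Pr(\Bin(r-1,p)\ge j-1)$. The second of these contains every section of $A$, so $u_j+o(1)$ is the largest measure of a section of $A$. If $h=2j+1$, then $u_j\ne u_{j+1}$: equality would mean $\Pr(Z>j-1)=\Pr(Z<j-1)$ for $Z\sim\Bin(2j-1,j/h)$, and after multiplication by $h^{2j-1}$ only the right side is divisible by $j+1$. Thus $j$ is almost always the same.

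Now condition on typical $\nu_1,\dots,\nu_{i-1}$. The measure of $A$ given $x_i=z$ increases with $z$, and it is close to two distinct fixed values at the two points of a typical $\nu_i$. Hence a terminal interval $X_i$ of measure $p+o(1)$ separates these two points for almost all $\nu_i$. It follows that $A\approx\{x:\sum_i\one_{X_i}(x_i)\ge j\}$ and $\mu(A)+\mu(A')=1-o(1)$.

\textbf{Step 3: undoing the compressions in (a).} We may assume $j\ge2$. Suppose that $B$ becomes a set of the above form when compressed in direction $i$, and that $\mu(B^+)\le v_j+\beta+o(1)$. Say that a line $y$ in direction $i$ has level $\sum_{t\ne i}\one_{X_t}(y_t)$. The section $B_y$ typically has measure close to $1$, $p$ or $0$ according as the level is above, equal to or below $j-1$. So $B^+$ contains almost all lines of level at least $j-1$. Moreover $B_y\subseteq(B^+)_{y'}$ for neighboring lines $y,y'$ of levels $j-1$ and $j-2$. The bound on $\mu(B^+)$ forces $B_y\approx(B^+)_{y'}$ for almost all such pairs. Two random lines of level $j-1$ are joined by a random walk of bounded length between the two levels, in which each step has bounded density with respect to a random neighboring pair. Hence almost all $B_y$ on level $j-1$ are close to a single set, and $B$ has the same form with a new $X_i$. We undo all $r$ compressions in this way. Finally, symmetry gives $X_1\approx\dots\approx X_r$.
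\end{proof}

\begin{lemma}\label{links}
Let $G$ be an $h$-graph on $V$ whose vertex links have density at least $1-\beta-o(1)$. Let $A_u$ be the giant of the link of $u$, and let $C_u$ be the component of $G\subseteq V^h$ containing $\{u\}\times A_u$. Then every $C_u$ is symmetric. If the $C_u$ are not all equal, there are exactly two of them, $C$ and $C'$. In that case there are $j\in\cJ$ and a set $X\approx\{u:C_u=C\}$ of density $p+o(1)$ such that $A_u\approx B_j(X)$ when $C_u=C$, $A_u\approx V^r\setminus B_j(X)$ when $C_u=C'$, and almost no $h$-set of type $j$ is an edge.
\end{lemma}
\begin{proof}
If all $C_u$ equal $C$, then Lemma \ref{giant}(a), applied in each link, gives $\mu(C^+)>1-\rho$. So $C$ is the only component of measure greater than $\rho$, and it is symmetric.

If $C_u\ne C_{u'}$, then $A_u\cap A_{u'}=\emptyset$. By Lemma \ref{extremal}(a) these giants are close to some $B_j(X)$ and to its complement. Any other giant is disjoint from one of them, so it is close to the other and meets it. With $W=\{u:C_u=C\}$, the non-edges are therefore almost exactly the tuples $(u,x)$ with $\one_W(u)+\sum_i\one_X(x_i)=j$. Symmetry in $u$ and $x_1$ shows that $\one_W-\one_X$ is almost constant, so $W\approx X$. Now $C$ contains almost all of $X^h$, and $C'$ contains almost all of $(V\setminus X)^h$. Each of them meets all its images under permutations, and so it is symmetric.
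\end{proof}

\section{Obtaining frameworks}
In this section and the next we consider a sequence that violates Theorem \ref{stability}. Thus no subsequence has a central bottleneck or a space barrier. There may be other bottlenecks, and we normalize them so that $p=\lfloor h/2\rfloor/h$.

Let $(X,J)$ and $(X',J')$ be bottlenecks. If $X$ and $X'$ split $V$ into four parts of linear size, then a positive proportion of the $(d-1)$-sets $Q$ have $|Q\cap X|=J-j$ and $|Q\cap X'|=J'-j$. The link of a typical such $Q$ has almost no weight on the $h$-sets of type $j$ with respect to either $X$ or $X'$. These sets have density at least $\beta+\Omega(1)$, contrary to the degree condition. Hence $X\approx X'$ or $X\cap X'\approx\emptyset$.

Passing to a subsequence, we obtain disjoint sets $X_1,\dots,X_t$ of density $p+o(1)$, where $0\le t\le3$, such that the set of any bottleneck of any subsequence is close to one of them. We may assume that the rest of $V$ is empty or has linear size. A $(d-1)$-set $Q$ is \emph{central} if $\big||Q\cap X_a|-(d-1)p\big|\le1$ for all $a\in[t]$.

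Identify $V$ with the set $[n]$ of colors. For $c\in S\subseteq V$ let $H_c^S=H_c[S-c]$ and $H^S=\bigcup_{c\in S}H_c^S$. For a $(k-1)$-set $R$ let $X_R=\{v:\omega(R+v)\ge1/2\}$. An $s$-set $S$ is \emph{representative} if
\begin{itemize}
\item[(R1)] $\delta_d(H_c^S)\ge(1-\beta-s^{-1/4})\binom sr$ for all $c\in S$;
\item[(R2)] for every $k$-set $e\subseteq S$, the proportion of $c\in S$ with $e\in H_c$ is $\omega(e)\pm s^{-1/4}$;
\item[(R3)] for every $(k-1)$-set $R\subseteq S$, the densities of the sets $X_a$, $X_R$ and $X_a\triangle X_R$, and the normalized total weight of each layer with respect to $X_R$, are the same in $S$ as in $V$ up to $s^{-1/4}$.
\end{itemize}
For $1/n\ll1/s\ll1/k$, McDiarmid's inequality shows that a random $s$-set through any given vertex is representative with probability at least $1-\exp(-s^{1/3})$. A \emph{tight component} of a $k$-graph is a class of edges under the equivalence relation generated by sharing a face.

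\begin{lemma}[Framework Lemma]\label{framework}
Let $1/n\ll1/s\ll1/k$. Every representative $s$-set $S$ can be assigned a tight component $K=K(S)$ of $H^S$ such that the following hold, where $K_c=K\cap H_c^S$.
\begin{itemize}
\item[(F1)] $K$ covers $S$, and its ordered edges form a connected subset of $S^k$.
\item[(F2)] $K_c\cap K_{c'}\ne\emptyset$ for all $c,c'\in S$.
\item[(F3)] The all-ones vector of $\mathbb R^S\times\mathbb R^S$ is a combination of the vectors $(\one_e,k\one_c)$, for $c\in S$ and $e\in K_c$, with all coefficients positive.
\item[(F4)] If $S'$ is representative and $|S\cap S'|=s-1$, then $K_c(S)\cap K_c(S')\ne\emptyset$ for some $c\in S\cap S'$.
\item[(F5)] If $v\notin S$ and $S+v$ satisfies (R1), then $K\cap H_v\ne\emptyset$, and $T+v\in H_c$ for some face $T$ of an edge of $K$ and some $c\in S\setminus T$.
\end{itemize}
\end{lemma}
\begin{proof}
Otherwise there is a subsequence of offending sets $S$ with $s\to\infty$. The \emph{giant} of a $d$-set is the giant of its link, taken in $H^S$ unless we name a color. The giant in any color is contained in the giant in $H^S$.

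Suppose that the systems $\{H_c^S\}_{c\in S}$ have a bottleneck or a space barrier $(X,J)$. By \eqref{layers} and (R2), a typical $R\subseteq S$ of type $J$ has $X_R\cap S\approx X$. By (R3), $(X_R,J)$ is then a bottleneck or a space barrier of $\bH$. We call this \emph{lifting}.

\textbf{Choice of $K$.} Call a $(d-1)$-set $Q$ \emph{pure} if the giants of all $d$-sets $Q+u$ lie in one tight component, and \emph{mixed} otherwise. Lemma \ref{links} attaches a partition of $S$ to each mixed set. Two mixed sets that differ in one vertex have almost the same partition, since it is determined by the giant of their union.

We claim that almost all central sets are pure. If not, then by the Cauchy--Schwarz inequality a positive proportion of the mixed central sets are joined to a single one by paths of at most $d-1$ steps through mixed sets. So there is a family of positive density of ordered mixed central sets with almost the same partition $(X,Y)$ and the same pattern with respect to it. Let $i$ be their type.

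Suppose that $P+u$ is mixed with this partition for a positive proportion of the $u\in X$. For such $u$ and typical $x\in X$ and $y\in Y$, the giants of $P+u+x$ and $P+u+y$ lie in different tight components. Hence $P+x$ and $P+y$ cannot both be pure, since both extend to $P+x+y$. So almost all $P+x$ or almost all $P+y$ are mixed, with the same partition. The second case is impossible: by Lemma \ref{links}, a typical $P+u+y$ would have a giant close to $B_j(X)$ as seen from $P+y$, and close to its complement as seen from $P+u$. Thus almost all $P+x$ are mixed. The same holds with $X$ and $Y$ exchanged.

Applying this to one coordinate after another, we find that almost all sets of type $i$ are mixed with partition $(X,Y)$. By Lemma \ref{links}, $(X,i+j)$ is a bottleneck. Lifting gives $X\approx X_a\cap S$ for some $a$. Hence $|i+j-kp|=|i-(d-1)p|\le1$, and the lifted bottleneck is central. This contradiction proves the claim.

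Pure sets that differ in one vertex have the same tight component. The vectors $(|Q\cap X_a|)_a$ of central sets are connected by single exchanges. So two random central sets are joined by a random walk of bounded length through central sets, each with a distribution of bounded density. Consequently one tight component $K$ contains the giants of all $Q+u$ for almost all central $Q$. We call these $Q$ the \emph{$K$-sets}.

\textbf{(F1) and (F4).} Clearly $K$ covers $S$. Take an ordered edge $(D,x)$ of $K$ with $x$ in the giant of $D$. Apply Lemma \ref{links} to the link of each $(d-1)$-subset of $D$. It shows that the component of $(D,x)$ in $S^k$ is invariant under the permutations of the positions $\{i,d+1,\dots,k\}$, for every $i\le d$. So this component is symmetric, which gives (F1). For (F4), take $Q$, $u$ and $c$ inside $S\cap S'$, where $Q$ is a $K$-set for both $S$ and $S'$. The giant of $Q+u$ in $H_c^{S\cap S'}$ has measure at least $\rho+\eta$, so it lies in the giants for both sets.

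\textbf{(F2) and (F5).} Let $Q$ be a $K$-set and $c\notin Q$. For almost every $u$ let $G_u$ be an $r$-graph on $S$ of density at least $1-\beta-o(1)$. We claim that some $G_u$ meets the link $L_u$ of $Q+u$ in $K_c$. Otherwise $L_u$ has density at most $\beta+o(1)$, and it almost contains a ball by Lemma \ref{extremal}(a). Now $v_j>\beta$ unless $r=j=2$. So almost every $L_u$ is close to a clique on a set $W_u$ of density $2/3$. The $L_u$ are the links of a $3$-graph, so $W_{u'}\approx W_u$ for a typical $u$ and almost all $u'\in W_u$. Then a typical vertex outside $W_u$ has a link of density at most $1/9+o(1)$, a contradiction. We obtain (F2) and (F5) by taking for $G_u$ the link of $Q+u$ in $H_{c'}^S$, the link of $Q+u$ in $H_v$, or the link of $Q+v$ in $H_c$.

\textbf{(F3).} Suppose that it fails. By Stiemke's lemma there are $w,w'\in\mathbb R^S$ with $w(e)+kw'(c)\ge0$ for all $e\in K_c$ and $\EE w+\EE w'\le0$, not all with equality. Adding a constant to $w$ and subtracting it from $w'$, we assume $\EE w=0$. If $w=0$, then $w'=0$, which is excluded. So we can scale to $\min w=w(v)=-1$. The numbers $t_c=\min\{w(e):e\in K_c\}$ have nonnegative mean. Also $t_v=O(1)$, since $K_v$ has positive density and $w+1\ge0$.

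Choose a random central set $Q$ with uniform marginals, by rounding the expected sizes of its intersections with the parts up or down. Since $w+1\ge0$, for every $c\ne v$ some $K$-set $Q$ avoiding $c$ and $v$ has $w(Q)\le o(1)$. If $t_c\ge-o(1)$, then Lemma \ref{extremal}(b) applies to $w+1$ and the giant of $Q+v$ in color $c$. It gives $\EE|w+1-(h/j)\one_W|=o(1)$ for some $W$ and some $j\in\cJ$, and this giant is close to $B_j(W)$. In particular
\begin{equation}\label{tc}
t_c\le w(Q)+o(1).
\end{equation}
So $t_c\le o(1)$ for all $c\ne v$, and hence $t_c\ge-o(1)$ for almost all $c$.

If $d\ge2$, tilt the marginals of $Q$ towards $S\setminus W$ by a small constant. The rounding still produces central sets, and we get $w(Q)\le-\kappa$, contrary to \eqref{tc}. If $d=1$, then almost every $v'\notin W$ has $w(v')=-1+o(1)$, and Lemma \ref{extremal}(b) applies to its giant in almost every color. So $(W,j-1)$ is a space barrier, and lifting gives a contradiction.
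\end{proof}

\section{From frameworks to Hamilton cycles}
Fix a large $s$. A \emph{tile} consists of $s$ disjoint \emph{clusters} $V_1,\dots,V_s\subseteq V$ whose transversals $S$ are all representative and induce the same labelled structure $(\{H_c^S\},K(S))$ on $[s]$. A tile may have an additional \emph{root} $v$. Then we require that all $S+v$ satisfy (R1) and induce the same labelled structure. The elements of a tile serve both as vertices and as colors.

\begin{lemma}\label{allocation}
There are $\gamma>0$ and $m_0$, depending on $s$, such that the following holds. Consider a tile with clusters of size $(1\pm\gamma)m$, where $m\ge m_0$, and ordered edges $e^-\in K$ and $e^+\in K_c$. We can order its vertices, from a transversal of $e^-$ to a transversal of $e^+$, and assign its colors bijectively to the positions, so that any $k$ consecutive vertices form an edge in the color of their first position, and the last $k-1$ positions have colors in $V_c$.
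\end{lemma}
\begin{proof}
If $e$ and $e'$ are adjacent ordered edges, then $ee'$ is a tight walk, and so is $e$ followed by its first vertex. By (F1) there is thus a colored walk of bounded length from $e^-$ to $e^+$ that visits every edge of $K$ and has any prescribed length modulo $k$. By (F5) we can include the root exactly once as a vertex and once as a color. We make the length congruent to the size of the tile.

Inserting another copy of an edge $e$ into the walk adds $(\one_e,\one_{c_1}+\dots+\one_{c_k})$ to the vector that counts the uses of each cluster, for any $c_i$ with $e\in K_{c_i}$. By (F1) and (F2) these vectors generate the lattice of integer pairs $(x,y)$ with $\sum x_i=\sum y_i\equiv0\pmod k$. The vector of uses still required lies in this lattice. By (F3) it is also a real combination of the generators with all coefficients $\Omega(m)$, if $\gamma$ is small. Round the coefficients down, and write the remainder as a bounded integer combination. This gives a walk that uses each cluster the right number of times, and we replace its entries by distinct elements of the clusters.
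\end{proof}

A tile $F$ is \emph{linked} to a tile $F'$ if there are ordered edges $e^+\in K_c(F)$ and $e^-\in K(F')$ with the following property: after the $i$th clusters of $e^+$ and $e^-$ are merged for each $i$, every transversal is an edge in every color of the cluster $V_c$ of $F$. By Lemma \ref{allocation}, a partition of $V$ into a cyclic sequence of linked and nearly balanced tiles gives a rainbow Hamilton cycle.

\begin{proof}[Proof of Theorem \ref{stability}]
An \emph{exchange sequence} is a sequence of $s+1$ representative sets that passes from a set to a disjoint set by exchanging one element at a time. Call $S$ \emph{typical} if such sequences join it to at least $3/4$ of all $s$-sets. By Markov's inequality, at least a $(1-s^{-2})$-proportion of the $s$-sets through any vertex are typical. A tile is typical if all its transversals are. Choose $1/n\ll1/m_2\ll1/m_1\ll1/m_0,\gamma$.

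Apply the weak regularity lemma to the $s$-graph of typical sets. After a few parts are discarded, the reduced $s$-graph has order divisible by $s$ and relative minimum vertex degree above $1-1/s$. So it has a perfect matching, by Daykin and H\"aggkvist \cite{DH}. We apply Erd\H os's theorem greedily in each matched tuple, each time to a most frequent labelled structure. This covers all but $n/m_2$ vertices by disjoint typical tiles with clusters of size $m_2$, which we call \emph{big}.

The remaining tiles are built from vertices removed from earlier tiles. A vertex of a big tile is \emph{available} as long as that tile has lost at most $\gamma m_2/2$ vertices. We shall remove $O_s(nm_1/m_2)$ vertices in total, so all but a small fraction of $V$ is always available. First, for each uncovered vertex $v$, Erd\H os's theorem gives a typical tile with root $v$ and available clusters of size $m_1$.

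Arrange the big and the rooted tiles cyclically, and let $F_1,F_2$ be consecutive. For any transversals $S_1,S_2$ of these tiles, at least a third of all $s$-sets $S'$ are available and are joined to both by exchange sequences. Erd\H os's theorem gives $3s$ sets of size $(2s+1)m_0$ on whose transversals $(S_1,S',S_2)$ these sequences have the same positions and the same labelled structures. Using a different portion of size $m_0$ each time, we turn the $2s+1$ members of the combined sequence into disjoint tiles. Consecutive ones are linked by (F4). The first was cut out of $F_1$ and the last out of $F_2$, so they are linked to these tiles as well. We do this for all consecutive pairs. At the end every cluster has lost at most a $\gamma$-proportion of its vertices. Hence $\bH$ has a rainbow Hamilton cycle, a contradiction.
\end{proof}

\section{Extremal systems}
We turn to Theorems \ref{main} and \ref{general}. Put $m=\lceil N/3\rceil(\lfloor2N/3\rfloor-1)$ if $r=2$, and $m=M(N)$ if $r\ge3$. For $r=2$ we have $M(N)=2N^2/9-N/3$ and $0\le m-M(N)\le2N/9$. So in all cases
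\begin{equation}\label{gap}
M(N)\le m\le M(N+1)-\kappa n^{r-1}.
\end{equation}
Suppose that there is a sequence of systems without rainbow Hamilton cycles in which every $d$-set misses fewer than $m$ edges in each color. By Theorem \ref{stability} we may assume that it has a space barrier $(X,J)$, or a central bottleneck $(X,J)$ with $j\le\ell$. Let $Y=V\setminus X$. From now on $x$ and $y$ denote vertices of $X$ and $Y$. Fix constants
\[
\gamma_0\ll\gamma_1\ll\dots\ll\gamma_{k+1}\ll\xi\ll1/k .
\]
Each of the layers $J\pm2$, if it exists, has positive mean weight. Indeed, either \eqref{layers} applies, or $r=2$ and there are $d$-sets in whose links this layer has density $4/9$ while layer $J$ has density $1/9$.

\subsection{Good sets and pieces}
\begin{lemma}\label{mixing}
Consider the $k$-sets containing a set $A$ in two consecutive layers, and assume that there are some in both. Give them values in $[0,1]$, with means $\alpha$ and $\alpha'$ on the two layers. Suppose that the product of the values has mean at most $\varepsilon$ over the pairs, one from each layer, that share a face. Then $\alpha+\alpha'\le1-\kappa\alpha\alpha'+C\varepsilon+o(1)$.
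\end{lemma}
\begin{proof}
Select each set independently with probability equal to its value. Restrict to $A$ together with $2k$ random vertices of each class. Sharing a face defines a connected biregular bipartite graph of bounded size, and with probability at least $1-C\varepsilon$ the selected sets are independent in it. In that case their densities on the two sides sum to at most $1$, and to at most $1-\kappa$ if both are nonzero. Both are nonzero with probability at least $\alpha\alpha'-o(1)$.
\end{proof}

For a vertex $u$, let $\alpha_u$ and $\alpha_u'$ be the means of $\omega(T+u)$ over the $(k-1)$-sets $T$ of type $J$ and $J-1$, respectively. Call $u$ a \emph{bridge} if $\omega(T+u)\omega(T'+u)$ has mean at least $\gamma_0$ over the pairs $T,T'$ of these two types that differ in one vertex. We now move $o(n)$ vertices between the classes, which changes all means by $o(1)$.

For a bottleneck, the degrees of the sets $Q+u$ with $Q$ of type $J-j$ give $\alpha_u+\alpha_u'\ge1-o(1)$. If $u$ is not a bridge, then Lemma \ref{mixing} shows that $\alpha'_u$ or $\alpha_u$ is $O(\gamma_0)$. We put $u$ into $X$ in the first case and into $Y$ in the second, and call it \emph{settled}. For a space barrier, we put $u$ into $X$ exactly when $\alpha_u\ge\gamma_0$, and the settled vertices are those of $Y$; here all bridges lie in $X$.

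In both cases layer $J$ has mean weight $O(\gamma_0)$ at each settled vertex $u$. Every set of the layers $J\pm1$ through $u$ contains a critical set through $u$. So these layers have mean weight $1-O(\gamma_0)$ at $u$.

A \emph{missing pair} is a pair $(c,e)$ with $e$ in layer $J\pm1$ and $e\notin H_c$. Let $A$ consist of at most $k$ vertices and at most one color. It is \emph{bad} if it lies in more than $\gamma_{|A|}n^{k+1-|A|}$ missing pairs, and \emph{good} if none of its subsets is bad. A set $B$ that is not bad lies in at most $C(\gamma_{|B|}/\gamma_t)n^{t-|B|}$ bad $t$-sets. Together with \eqref{layers} this gives the following facts.
\begin{itemize}
\item[(G1)] Almost all sets of each size are good, and all settled vertices are good. A good pair $(c,e)$ with $e$ in layer $J\pm1$ has $e\in H_c$.
\item[(G2)] A good set remains good when an element is added, with at most $\xi^3n$ exceptions.
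\item[(G3)] If $A$ is a minimal bad set of vertices, then at most $\xi^3\gamma_{|A|}n^{k-|A|}$ of the $k$-sets containing $A$ contain another minimal bad set.
\end{itemize}
For (G3), apply the bound above to the intersection $B$ of the two minimal bad sets. The remaining $k$-sets containing $A$ are called \emph{$A$-clean}. By Lemma \ref{mixing} we also have the following.
\begin{itemize}
\item[(G4)] Layer $J$ has total weight at most $\xi^3n^{k-1}$ at each good vertex that is not a bridge.
\end{itemize}

A \emph{piece} is a rainbow path with at most $2k$ edges whose \emph{ends}, the first and the last $k-1$ vertices, are good sets. An end is \emph{red} if its type is $J$ or $J+1$, and \emph{blue} if its type is $J-1$ or $J-2$. A \emph{crossing} is a piece with a red and a blue end. Pieces are \emph{disjoint} if they share no vertex and no color. Paths are described by words in the letters $X$ and $Y$, and a \emph{window} is a block of $k$ consecutive positions. By (G1) and Erd\H os's theorem, the following pieces exist, and their unprescribed vertices and colors can avoid any $o(n)$ given ones.
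\begin{itemize}
\item[(P1)] If $H_c$ has positive density in a layer, there is a one-edge piece of color $c$ with any word of that type.
\item[(P2)] If a layer has positive mean weight, there is a piece with up to $k$ edges and any $k$-periodic word of that type. If the layer has positive mean weight at $u$, there is such a piece with $k$ edges and middle vertex $u$.
\item[(P3)] Every bridge $u$ is the middle vertex of a crossing.
\end{itemize}
For (P3), blow up a pair $T=P+x$, $T'=P+y$ and take the path $xP_1uyP_2$, where $P_1$ and $P_2$ are copies of $P$.

\subsection{Completing the cycle}
\begin{lemma}\label{filling}
Consider a cyclic word with $|X|$ letters $X$ and $|Y|$ letters $Y$. Suppose that $o(n)$ disjoint pieces, covering all bad vertices and colors, are placed on it at mutual distance at least $k$, in agreement with the letters. If every window not inside a piece has type $J\pm1$, then $\bH$ has a rainbow Hamilton cycle.
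\end{lemma}
\begin{proof}
The \emph{slots} are the positions outside the pieces and the colors of the windows not inside a piece. Fill them with the remaining elements by a random bijection that respects $X$, $Y$ and the colors. A slot is \emph{suitable} for an element $v$ if putting $v$ there would make all its windows good, colors included. By (G1), (G2) and concentration, we can fix an outcome in which only $o(n)$ windows are not good, and each remaining element has at most $\xi n$ unsuitable slots of its kind.

Empty the slots of all windows that are not good or that meet a piece. Now the filled part of every window not inside a piece is good. We refill the $o(n)$ empty slots $\pi$ one at a time, keeping this property. Take an unused element $v$ of the right kind. By (G2) there is a slot $\pi'$, suitable for $v$ and far from all slots emptied or changed so far, whose occupant can be put at $\pi$. Move it there and put $v$ at $\pi'$. At the end all windows are edges of their colors, by (G1).
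\end{proof}

\begin{lemma}\label{two}
There are no two disjoint crossings.
\end{lemma}
\begin{proof}
Suppose that there are. Cover each remaining bad vertex $u$ by a piece with two ends of type $J$ or two ends of type $J-1$. This is possible by (P2), since $\alpha_u$ or $\alpha_u'$ is at least $\gamma_0/2$. By the degrees of the critical sets, each color has positive density in one of the layers $J-1,J,J+1$. So each remaining bad color lies in a one-edge piece whose first and last vertices are in the same class. Every new piece has two red ends or two blue ends.

A red end extends to a periodic word of type $J+1$. If $J+2\le k$, replacing $YX$ by $XY$ in such a word, from some period onwards, creates a single window of type $J+2$, which we cover by (P2). These moves connect all periodic words of type $J+1$; if $J+1=k$, there is only one such word. Thus any two red ends at distance at least $C$ can be joined, and so can two blue ends. We obtain a cyclic word of length $n$ that consists of the two crossings, a red arc containing the red pieces, and a blue arc containing the blue pieces. As $|J-kp|\le1$, we can choose the lengths of the arcs so that there are $|X|+o(n)$ letters $X$.

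Since $k\ge3$ and $0<p<1$, either the red arc has linear length and $J+2\le k$, or the blue arc has linear length and $J\ge2$. By symmetry assume the former. Trade red periods for blue ones until there are at most $|X|$ letters $X$. Then change $o(n)$ well separated letters $Y$ of the red arc to $X$, and cover each resulting run of $k$ windows of type $J+2$ by (P2). Lemma \ref{filling} gives a rainbow Hamilton cycle, a contradiction.
\end{proof}

\subsection{Gains and losses}
By (P3) and Lemma \ref{two} there is at most one bridge. If there is a bridge $z$, then every crossing contains $z$, and we put $V'=V-z$ and $Z=\emptyset$. If there is none, we put $V'=V$, fix a crossing if one exists, discard its colors, and let $Z$ be the set of its good vertices. In both cases we also discard $o(n)$ colors, so that each remaining color has $o(n^k)$ edges in layer $J$.

From now on $\omega$ is the average over the remaining colors, and we reset it to $0$ on the sets of layer $J$ that meet $Z$. By (G4) the reset removes weight at most $C\xi^3n^{k-1}$. We keep the same bad sets, and all counts take place in $V'$ unless we say otherwise.

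Let $\mathcal A$ be the family of minimal bad subsets of $V'\setminus Z$. For $A\in\mathcal A$, let $\alpha=\alpha(A)$ be the mean of $\omega$ over the sets of layer $J$ containing $A$. Let $\sigma^\pm=\sigma^\pm(A)$ be the mean of $1-\omega$ over those of layer $J\pm1$. An empty mean is $0$. Since $A$ is bad, $\sigma^++\sigma^-\ge\kappa\gamma_{|A|}$.

\begin{lemma}\label{account}
Let $J\ge1$.
\begin{itemize}
\item[(a)] Every set of layer $J$ with nonzero weight contains a member of $\mathcal A$.
\item[(b)] If $A\in\mathcal A$ meets both $X$ and $Y$, then $\alpha\le C\xi^3\gamma_{|A|}$.
\item[(c)] If $A\in\mathcal A$ lies in $X$, then $\sigma^+\ge\alpha+\kappa\alpha(1-\sigma^+)-C\xi^3\gamma_{|A|}$. If $A$ lies in $Y$, the same holds for $\sigma^-$.
\end{itemize}
\end{lemma}
\begin{proof}
An edge $e$ of layer $J$ with good faces $e-x$ and $e-y$ is a crossing. This gives (a), and also (b) by taking $x,y\in A$ and using (G3).

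For (c), let $A\subseteq Y$ and $|A|\ge2$. Let $e$ and $e'=e-x+y$ be $A$-clean sets of the layers $J$ and $J-1$ that avoid $Z$. Order their union as $(x,a_1,\dots,a_2,y)$ with $a_1,a_2\in A$. The end $e-a_2$ is good and red, and the end $e'-a_1$ is good and blue. So $e$ and $e'$ are not edges of two different colors, and $\omega(e)\omega(e')=o(1)$. Now (G3) and Lemma \ref{mixing} apply. The case $A\subseteq X$ is symmetric. If $|A|=1$, then Lemma \ref{mixing} applies because the vertex is not a bridge.
\end{proof}

Below we charge to each $A\in\mathcal A$ the weight of the sets of layer $J$ containing it, which is its \emph{gain}. We credit it with the sum of $1-\omega$ over the $A$-clean sets of the layers $J\pm1$, which is its \emph{loss}. By (G3), ignoring the sets that are not clean causes an error of at most $C\xi^3(\sigma^++\sigma^-)n^{k-|A|}$.

\section{Bottlenecks}
Suppose that $(X,J)$ is a central bottleneck. Then all vertices of $V'$ are good, so all members of $\mathcal A$ have at least two vertices. Let $Q$ be a uniformly random good $(d-1)$-subset of $V'$ of type $J-j$. Let $a$ and $b$ be the numbers of vertices of $V'\setminus Q$ in $X$ and in $Y$, and put $N'=a+b$.

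\begin{lemma}\label{count}
Let $m'$ be the larger of the mean missing weights of $Q+x$ and of $Q+y$. Then $m'\ge M(N')$.
\end{lemma}
\begin{proof}
Put $B=\binom aj\binom b\ell$ and $\lambda=\sum_{A\in\mathcal A}(\sigma^++\sigma^-)n^{-|A|}$. We claim that the mean missing weight of $Q$ is at least $(1+\kappa\lambda)B$.

Fix $A\in\mathcal A$. The good subsets of an $A$-clean set are those not containing $A$. So up to the error just mentioned, the loss minus the gain of $A$, summed over the good $Q$, equals
\[
\sum_{Q\not\supseteq A}\big(\sigma^+n_Q^++\sigma^-n_Q^--\alpha n_Q^0\big).
\]
Here $Q$ runs over all $(d-1)$-sets of type $J-j$, and $n_Q^+,n_Q^-,n_Q^0$ count the sets containing $Q\cup A$ in the layers $J+1,J-1,J$. If the layer $J\pm1$ has sets containing $A$, then $\sum n_Q^\pm=\Theta(n^{k-|A|})$. The only exception is $\sum n_Q^-$ when $j=1$ and $A\subseteq X$. In that case the degrees of the $d$-sets of type $J-1$ containing $A$ give $\sigma^-\le\alpha+o(1)$, and so $\sigma^-\le C\sigma^+$ by Lemma \ref{account}(c).

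If $A\subseteq Y$ and $1\le t=|A\setminus Q|\le\ell+1$, then $n_Q^0/n_Q^-=(\ell+1-t)/\ell+o(1)$. The terms with $t\ge2$ make up a positive proportion of $\sum n_Q^-$, because $|A|\ge2$. Hence $\sum n_Q^0\le(1-\kappa)\sum n_Q^-$. Similarly $\sum n_Q^0\le(1-\kappa)\sum n_Q^+$ if $A\subseteq X$. By Lemma \ref{account}, the displayed sum is therefore at least $\kappa(\sigma^++\sigma^-)n^{k-|A|}$ in all cases. This proves the claim.

The mean weight of layer $J$ at $Q$ is at most $C\lambda B$, again by Lemma \ref{account}. So we have
\[
N'm'\ge(1+\kappa\lambda)hB\qquad\text{and}\qquad m'\ge(1-C\lambda)B\max\{j/a,\ell/b\}.
\]
Write $a=pN'+s$, where $s=o(n)$. Then $hB/N'=(1+o(|s|/n))M(N')$, and the maximum is at least $(1+\kappa|s|/n)h/N'$. If $\lambda$ is at most a small constant times $|s|/n$, the second inequality gives $m'\ge M(N')$. Otherwise the first one does.
\end{proof}

If there is no bridge, then $N'=N+1$ and $m'\le m+C\xi^3n^{r-1}$, contrary to \eqref{gap}. So there is a bridge, $N'=N$ and $M(N)\le m'<m$. This is a contradiction if $r\ge3$. For $r=2$ we need a finer count.

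\begin{lemma}
Let $r=2$ and suppose that there is a bridge. Then some $d$-set has missing weight at least $m$ in $V'$.
\end{lemma}
\begin{proof}
Suppose not. Here $j=1$, $a+b=N$, and $V'$ contains no crossing. Put $L=k-J\ge2$. Call a $d$-set \emph{low} if it has type $J-1$ and \emph{high} if it has type $J$. For a $(k-1)$-set $T$ let $\deg_X(T)=\sum_x\omega(T+x)$ and $\deg_Y(T)=\sum_y\omega(T+y)$. We say that $T$ is \emph{deviant} if it has type $J-1$ and $\deg_Y(T)<\xi n$, or type $J$ and $\deg_X(T)<\xi n$.

\textbf{Step 1: flips.} A \emph{flip} is a member $A$ of $\mathcal A$ that lies in a low or a high set. The degree condition gives $\sigma^-+\sigma^+/4\le\alpha+o(1)$ if $A$ lies in a low set, and $\sigma^+\le\alpha+o(1)$ if it lies in a high set. If a flip lies in no low set, then $\sigma^-=0$. Hence $\alpha\ge\kappa\gamma_{|A|}$. By Lemma \ref{account}, either $A\subseteq X$ and $\sigma^+\ge1-C\xi^3$, or $A\subseteq Y$ and $\sigma^-\ge1-C\xi^3$. So all but a $C\xi^2$-proportion of the $(k-1)$-sets containing $A$, of type $J$ or $J-1$ respectively, are deviant.

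Call a $(k-1)$-set \emph{rare} if it is one of these exceptions or contains two flips. If $k=4$ and $J=2$, we also call $\{x,y,y'\}$ rare if it is not deviant while $\{x',y,y'\}$ is deviant for all but $\xi n$ vertices $x'$.

For a good low set $S$, let $U(S)$ count the $y$ with $S+y$ deviant, let $D(S)$ count the $x$ for which $S+x$ contains a flip, and let $E(S)$ count the other $x$ with $S+x$ deviant. Let $U,D,E$ be the means of these numbers, and let $\Sigma=U+D+E$. By (G3), each flip $A$ is the only flip in $S+v$ for at least $\kappa n^{k-1-|A|}$ of the counted pairs $(S,v)$. Every deviant set without a flip is counted as well. So there are at most $C\Sigma n^d$ deviant sets and at most $C\xi\Sigma n^d$ rare sets.

\textbf{Step 2: links of low sets.} Fix a good low set $S$. By (G2), $S+v$ is good for all but $\xi^3n$ vertices $v$. Delete the vertices $v$ with $S+v$ rare, and let $R(S)$ be their number. Call $v$ \emph{$X$-heavy} if $\deg_X(S+v)\ge\xi n$, and define \emph{$Y$-heavy} in the same way.

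Suppose that $s\in S$ and that $S+v-s$ is a good low or high set. If $v$ is heavy towards a class, then an ordering of $S+v$ that starts with $s$ can be extended by a vertex of that class to a good end, in many ways and colors. We call $s$ an \emph{exit} for $v$ in the following cases.
\begin{itemize}
\item If $S+v$ contains a flip, which lies in the class of $v$, the exits are the vertices of the flip in $S$. Here $S+v$ is deviant.
\item If $S+v$ contains no flip and $v\in Y$, the exits are the vertices of $S\cap Y$.
\item If $S+v$ contains no flip and $v\in X$, all vertices of $S$ are exits. Here $v$ is not $Y$-heavy. Otherwise, for $s\in S\cap Y$, some edge $S+v+y$ would have the good blue face $S+y$ and the good red face $S+v+y-s$.
\end{itemize}
In each case an exit leads to a red end if $v$ is $X$-heavy, and to a blue end if $v$ is $Y$-heavy. Hence an $X$-heavy vertex has no neighbor $y$ with $S+y$ good in the link of $S$, and a $Y$-heavy vertex has no neighbor $x$ with $S+x$ good. Let $Y_S$ be the set of $Y$-heavy vertices, and let $X_S$ consist of the other vertices.

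Call $v\in X_S$ \emph{full} if $\deg_X(S+v)\ge a-\xi n/2$, and $v'\in Y_S$ \emph{full} if $\deg_Y(S+v')\ge b-\xi n/2$. We claim that $\omega(S+v+v')=0$ for such $v$ and $v'$. Otherwise order this edge as $(v,S,v')$, where $S$ starts with an exit for $v'$ and ends with an exit for $v$. Extending it on both sides gives a crossing.

By the list above, such an order exists unless $d\ge2$, $v,v'\in Y$ and $|S\cap Y|=1$. In that case $k-2=J\le k/3+1$, so $k=4$ and $S=\{x,y\}$. We use the order $(v,x,y,v')$, which extends to a red end on the left. As $S+v'$ is not rare, at least $\xi n$ vertices $x'$ have $\deg_Y(\{x',y,v'\})\ge\xi n$. As $v'$ is full, the path extends on the right by $y',x'$ in at least $\kappa\xi^2n^2$ ways, counted with weights. Most of these give a good blue end, which proves the claim.

Compare the link with the disjoint union of the cliques on $X_S$ and $Y_S$. There are at most $\xi^3n$ vertices that are not full, and the weighted degree of each is at least $\xi n/3$ below its degree in the two cliques. So the missing weight of $S$ is at least $|X_S||Y_S|$. We have $|X_S|+|Y_S|=N-1-R(S)$ and $m=\lceil N/3\rceil(N-1-\lceil N/3\rceil)$, and $|X_S|$ is close to $N/3$. Hence $|X_S|\le\lceil N/3\rceil-1+CR(S)$. On the other hand $|X_S|\ge a+U(S)-D(S)-R(S)$. Writing $u=\lceil N/3\rceil-1-a$ and averaging, we obtain
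\begin{equation}\label{low}
u+D-U\ge-C\xi\Sigma .
\end{equation}

\textbf{Step 3: links of high sets.} Let $S$ be good and high, and let $e=S+y+y'$ have nonzero weight. We disregard $e$ if it has a rare face, or if $S+y$ and $S+y'$ are both deviant. By Step 1 and (G2) this excludes at most $C\xi\Sigma n^{d+1}$ sets. We claim that all $J$ faces $e-x$ are then deviant. If $e$ contains a flip, the flip lies in $Y$, and the claim holds because $e-x$ is not rare. Otherwise suppose that $e-x$ and, say, $e-y'$ are not deviant. Then the order $(x,y,\dots,y')$ extends to a red end on the left and to a blue end on the right, a contradiction.

Let $T$ be a deviant set of type $J-1$ that is not rare. Let $t\ge2$ be the size of its flip, or $t=L$ if it has none. Then $T$ has $t$ good low subsets. Each of the $a$ sets $T+x$ has at most $\binom L2-\binom{L-t}2\le t(L-3/2)$ good high subsets. The number of high sets is $a(L-1)/(Jb)$ times the number of low sets. So the mean weight of layer $J$ at a good high set is at most
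\[
\frac{L-3/2}{L-1}\,bU+C\xi b\Sigma .
\]

Next we count the loss in layer $J+1$. Let $A\subseteq X$ be a flip, so that $2\le|A|\le J$. Each $(k-1)$-set of type $J$ containing $A$ contributes at most $|A|$ to $\sum_SD(S)$. The sets of layer $J+1$ containing $A$ are $(a-1)/(J+1-|A|)$ times as many. They have mean weight at most $C\xi^3$, and each $A$-clean one has $|A|(L-1)$ good high subsets. This gives a mean loss of at least $(1-C\xi)\frac J{J-1}bD$; if $J=1$, then $D=0$. Moreover, each deviant $(k-1)$-set of type $J$ without a flip has missing weight at least $n/4$ on sets without flips. This gives a further mean loss of $\kappa bE$.

Put $b_0=b-u=\lfloor2N/3\rfloor+1$. The mean missing weight of a good high set is thus at least
\[
\binom b2+b(D-U+\kappa\Sigma)=\binom{b_0}2+b(u+D-U+\kappa\Sigma)-\frac{u(u+1)}2 .
\]
By \eqref{low} and $|u|\le|u+D-U|+\Sigma$, the middle term is $\Omega(b|u|)$. The last term is at most $u^2$ in absolute value, and $u=o(n)$. So the mean is at least $\binom{b_0}2\ge m$, a contradiction.
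\end{proof}

\section{Space barriers}
It remains to exclude a space barrier. Now $d=1$, $k=h$ and $J=j-1$. Put $a=|X|$, $b=|Y|$ and $\Delta=jn-ka=o(n)$. In a cyclic word of length $n$ with $a$ letters $X$, the types of the windows sum to $jn-\Delta$. An edge $e$ of layer $j-1$ is \emph{useful} if two of its faces $e-y$ are good.

\begin{lemma}\label{word}
No cyclic word of length $n$ with $a$ letters $X$ carries $o(n)$ disjoint pieces, at mutual distance at least $k$, such that all windows not inside a piece have type $j$. In particular $\Delta\ge1$, and there are no $\Delta$ vertex-disjoint useful edges of distinct colors.
\end{lemma}
\begin{proof}
Given such a word, we add further pieces in its periodic stretches. Each remaining bad vertex $u$ lies in $X$ and has $\alpha_u\ge\gamma_0/2$, so (P2) covers it without a change of the word. Each remaining bad color has positive density in layer $j$ or $j-1$, by the degrees in $Y$. In the first case we use (P1). In the second, we replace a pair $XY$ by $YX$ in three consecutive periods. This creates one window of type $j-1$ and one of type $j+1$, which we cover by (P1) and (P2). Lemma \ref{filling} then gives a contradiction.

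For the second statement let $n'=n-5k|\Delta|$ and $a'=a-5j|\Delta|$. Take the cyclic word of length $n'$ whose $i$th letter is $X$ when $\lfloor ia'/n'\rfloor>\lfloor(i-1)a'/n'\rfloor$. All its windows have type $j$, except for $|\Delta|$ windows of type $j-\operatorname{sgn}\Delta$. No two of these are consecutive, because they correspond to values of $ia'/n'$ in an arc of length $|\Delta|/n'$ modulo $1$. After each of them insert five copies of the next window. If $\Delta\le0$, cover the exceptional windows by (P2). If $\Delta>0$, they begin and end with $Y$, so useful edges can be placed on them.
\end{proof}

\subsection{The case $j\ge2$}
Let $\Gamma$ be the total weight of the useful edges in $V'$. Their vertices are good, so by (G4) each vertex carries at most $\xi^3n^{k-1}$ of this weight, and so does each color. Lemma \ref{word} and a greedy choice give $\Gamma\le C\xi^3\Delta n^{k-1}$. Each $y\in Y$ lies in $B=\binom{|X\cap V'|}{j-1}\binom{b-1}\ell$ sets of layer $j-1$ in $V'$. We claim that
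\begin{equation}\label{space}
\sum_{y\in Y}(\text{missing weight of $y$ in $V'$})\ge bB-k\Gamma .
\end{equation}
In this sum a $k$-set $e$ is counted $|e\cap Y|$ times, so every loss is counted. Let $A\in\mathcal A$. If $A\subseteq Y$, then $|A|\ge2$ and the $A$-clean edges of layer $j-1$ are useful. If $A\subseteq X$ and $|A|\le j$, then the sets containing $A$ in the layers $j-1$ and $j$, counted with these multiplicities, are in the ratio $(j-|A|)/j+o(1)$. So by Lemma \ref{account} the loss of every $A$ exceeds its gain from edges that are not useful, by at least $\kappa(\sigma^++\sigma^-)n^{k-|A|}$. This proves \eqref{space}. Hence
\begin{equation}\label{near}
B\le m+C\xi^3\Delta n^{r-1}.
\end{equation}

Write $\Delta=j+ks$, so that $a=pN-s$, $b-1=qN+s$ and $s>-p$. Then
\[
\frac B{M(N)}=1+(1+o(1))\frac{ks'}{jN},
\]
where $s'=s$ if there is a bridge and $s'=s+j-1$ otherwise.

\textbf{Suppose that $k\ge4$.} By \eqref{near} there is a bridge $z$, and $s\le0$. Let $\pi_1\dots\pi_N$ be the word with $\pi_i=X$ when $\lfloor ip\rfloor>\lfloor(i-1)p\rfloor$. All its windows have type $j$.

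First let $s<0$. Then this word has $a-1$ letters $X$, and we close it into a cycle through $z$. The window with $t$ positions before $z$ has type $j+\lfloor-p-pt\rfloor-\lfloor s-pt\rfloor\in\{j-1,j\}$. So $\Delta$ of the $k$ windows through $z$ have type $j-1$, and the others have type $j$. Adding the missing weight through $z$ to \eqref{space} gives
\[
(j-1)(1-\alpha_z')+j(1-\alpha_z)\le-s+C\xi^3\le\frac{j-1}k+C\xi^3 .
\]
Hence $\Delta(1-\alpha_z')+(k-\Delta)(1-\alpha_z)\le(k-1)/k+C\xi^3$. By the union bound, a random choice of vertices and colors around $z$ is a piece with positive probability. This contradicts Lemma \ref{word}.

Now let $s=0$. Then $B=m$, so \eqref{space} shows that there is a useful edge in $V'$. It also shows that $1-\omega$ sums to at most $k\Gamma\le C\xi^3n^{k-1}$ over the $k$-sets that contain $z$ and meet $Y$. Change $\pi_N=X$ to $Y$. The word now has $a-1$ letters $X$, and its last window has type $j-1$ and begins and ends with $Y$. Place the useful edge there. Delete the first three periods, append three periods of type $j$, and close the word through $z$. Every window through $z$ contains a letter $Y$, because $\pi_1=Y$ and $\ell\ge2$. So a random choice around $z$ again gives a piece, contrary to Lemma \ref{word}.

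\textbf{Suppose that $k=3$ and $\Delta\ge2$.} Here $j=2$ and $b-1=(N+\Delta-2)/3\ge\lceil N/3\rceil$. By \eqref{near} there is a bridge, $\Delta\le4$ and $B=m$. Let $Y_1$ be the union of the pairs $A\in\mathcal A$ inside $Y$ with $\alpha(A)\ge\xi$. By Lemma \ref{word} no four of these pairs are disjoint. Each vertex of $Y$ is settled, so it lies in at most $C(\gamma_0/\gamma_2)n$ bad pairs. Hence $|Y_1|\le\xi^3\gamma_1n$.

Repeat the count \eqref{space}, giving the vertices of $Y_1$ multiplicity $1/4$. This has a negligible effect on the singletons in $\mathcal A$. The other members of $\mathcal A$ have no gain from clean sets, except for pairs $A\subseteq Y$. Suppose that such a pair has an $A$-clean edge in layer $1$. Then the $A$-clean sets of layer $0$ have weight $o(1)$, as in the proof of Lemma \ref{account}, so the loss of $A$ is at least $(3/2-\xi)b$. Its gain is at most $a/2=(1+o(1))b$ if $A\subseteq Y_1$, and at most $2\xi a$ otherwise. So the weighted mean of the missing weights is at least $B=m$, a contradiction.

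\textbf{Suppose that $k=3$ and $\Delta=1$.} Here we undo the reset of $\omega$ and work in $V$. We have $a(b-1)=m+1$. Call a pair $xy$ \emph{weak} if $\deg_X(xy)<\xi n$. Every edge $xyy'$ contains a weak pair. Otherwise it extends to a piece $x'yxy'x''$, which fits the word in the proof of Lemma \ref{word}. Let $w(y)\le\xi^3n$ be the number of weak pairs at $y$, and let $W=\sum_yw(y)$. By the degree condition, layer $1$ has weight more than $0.6nw(y)$ at $y$. In particular $W>0$, and the edges $xyy'$ with $xy$ not weak have weight at least $nw(y)/4$ at $y$.

In such an edge $xy'$ is weak. We call the edge \emph{special at $y$} if also $\deg_Y(xy')\ge\xi n$; the others have total weight at most $\xi nW$. A special edge extends in many ways to a crossing $x'yxy'y''$. So no two special edges of different colors are disjoint. Let $Y_0=\{y:w(y)>0\}$. The edges special at vertices of $Y_0$ have weight at least $nW/5$ and at most $|Y_0|W$. Hence $W\ge|Y_0|\ge n/5$, and the special edges have weight at least $n^2/25$.

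It follows that some vertex $z$ carries $\kappa n^2$ of this weight, and then all special edges contain $z$. By (G4), $z\in X$. Therefore $W\le5n$, and at least $\kappa n$ vertices $y'$ form a weak pair with $z$. No edge is special at such a vertex $y'$. Thus $\kappa n\cdot n/4\le\xi nW\le5\xi n^2$, a contradiction.

\subsection{The case $j=1$}
Now $k=3$, $J=0$ and $b-1=(2N+\Delta-1)/3$. Every $H_c[Y]$ has minimum degree at least $g=\binom{b-1}2-m+1$. One checks that $g=\Delta$ for $\Delta\le2$, and $g\ge\kappa\Delta n$ for $\Delta\ge3$.

Call a pair in $Y$ \emph{weak} if its $X$-degree is below $\xi n$, and let $w(y)\le\xi^3n$ count the weak pairs at $y$. An edge inside $Y$ is \emph{usable} if it has at most one weak pair. It then extends to a piece with word $XYYYX$. As in Lemma \ref{word}, there are no $\Delta$ disjoint usable edges of distinct colors. The edges inside $Y$ have weight at least $g+(a-\xi n)w(y)$ at $y$, and at most $2\xi^3nw(y)$ of them are not usable. Hence
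\begin{equation}\label{usable}
\text{the usable edges have weight at least }g+nw(y)/4\text{ at each }y\in Y.
\end{equation}
This is a contradiction if $\Delta=1$, and also if $\Delta\ge3$, by (G4) and a greedy choice.

Let $\Delta=2$. Consider the word obtained from $(XYY)^a$ by inserting $YY$. By Lemma \ref{word}, there is no rainbow path with two edges inside $Y$ whose end pairs are not weak. In particular every pair in $Y$ has $Y$-degree at most $\xi n$. Fix a usable edge $f$ and discard its color; the argument for \eqref{usable} is unaffected. Every usable edge meets $f$, so a vertex $y\notin f$ has usable weight at most $3\xi n$, and therefore $w(y)=0$. Thus all weak pairs lie in $f$, and there is at most one.

Consequently, two edges inside $Y$ of different colors are never disjoint and never share exactly two vertices. Take two colors $c$ and $c'$. The $3$-graph $H_c[Y]$ has at least $2b/3$ edges, so it contains a sunflower with four petals. Every edge of $H_{c'}[Y]$ meets its kernel. Let $e$ be an edge of the sunflower, and let $v\in e$ lie outside the kernel. Since $g=2$, some edge $e'\ne e$ of $H_{c'}[Y]$ contains $v$. Then $|e\cap e'|=2$, a contradiction.

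This excludes the last case and completes the proofs of Theorems \ref{main} and \ref{general}. \qed

\section{Concluding Remarks}
For $r\ge3$ and $pN\notin\mathbb Z$, a gap of order $n^{r-1}$ remains between Theorem \ref{general} and Proposition \ref{lower}. It comes from rounding the sizes of $X$ and $Y$. We expect that the construction gives the truth.

\begin{conjecture}
Let $1\le d\le k-3$ and let $n$ be large. The greatest value of $\min_i\delta_d(H_i)$ over the $k$-graph systems without a rainbow Hamilton cycle is attained by Proposition \ref{lower} with $a=\lfloor pN\rfloor$ or $a=\lceil pN\rceil$.
\end{conjecture}

Sections 2--5 apply to this problem without change. What is missing is a refinement, for $r\ge3$, of the counts in Sections 6 and 7.

\end{document}
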